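\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true, pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]

\def \rr {\mathbb{R}}
\def \rn {\mathbb{R}^n}
\def \eps {\epsilon}
\def \crit {{2^\star}}

\title[Pucci-Serrin conjecture]{Critical dimensions for polyharmonic operators: An elementary proof of the Pucci-Serrin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J40, Secondary 35B33, 35J61, 34C10}

\begin{document}
\begin{abstract} We give a short proof of Robert's theorem that the Pucci-Serrin conjecture on critical dimensions holds for solutions of bounded energy, and we then remove the bound on the energy. The tools are Rolle's theorem and integration by parts in one variable.
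\end{abstract}
\maketitle

\section{Introduction}
Fix two integers $k\geq 1$ and $n>2k$, and set $\crit:=\frac{2n}{n-2k}$. On the unit ball $B\subset\rn$, we study the radial solutions $u\in C^{2k}(\overline{B})$ of
\begin{equation}\label{eq:u}\left\{\begin{array}{cc}
(-\Delta)^k u-\lambda u=|u|^{\crit-2}u&\hbox{ in }B\\
u=\partial_\nu u=\dots=\partial_{\nu}^{k-1}u=0&\hbox{ on }\partial B
\end{array}\right\}
\end{equation}
where $\lambda>0$ and $\Delta=\sum_i\partial_i^2$. No sign is imposed on $u$. Pucci and Serrin \cite{PS} call the dimension $n$ {\it critical} when \eqref{eq:u} has no nontrivial radial solution for all small $\lambda>0$, and they predicted the following.

\begin{conj}\label{conj} Every dimension $n$ with $2k<n<4k$ is critical.
\end{conj}

No other dimension is critical, since positive radial solutions exist for all small $\lambda>0$ when $n\geq 4k$ (Br\'ezis-Nirenberg \cite{BN}, Edmunds-Fortunato-Jannelli \cite{EFJ}, Grunau \cite{G:existence}). Our first aim is an elementary proof of the main result of Robert \cite{R}:

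\begin{theorem}[Robert \cite{R}]\label{th:1} Suppose that $2k<n<4k$ and let $M>0$. There is $\lambda_0(n,k,M)>0$ such that, when $0<\lambda<\lambda_0(n,k,M)$, the only radial solution of \eqref{eq:u} with $\Vert u\Vert_{\crit}\leq M$ is $u\equiv 0$.
\end{theorem}

The bound $M$ enters our proof through a single inequality, and one more integration by parts provides a substitute that holds for all radial solutions. This settles Conjecture \ref{conj}:

\begin{theorem}\label{th:2} Suppose that $2k<n<4k$. There is $\lambda_0(n,k)>0$ such that, when $0<\lambda<\lambda_0(n,k)$, the only radial solution of \eqref{eq:u} is $u\equiv 0$.
\end{theorem}

\noindent To our knowledge, Theorem \ref{th:2} was previously available only in these cases, all obtained from identities of Pohozaev type:
\begin{itemize}
\item $k=1$, by Br\'ezis-Nirenberg \cite{BN};
\item $k=2$, and $n=2k+1$ for every $k$, by Pucci-Serrin \cite{PS};
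\item $n\leq 2k+5$, by Bernis-Grunau \cite{BG} and Grunau \cite{G:II}.
\end{itemize}
For positive solutions, the whole range $2k<n<4k$ is due to Grunau \cite{G:positive}. Radial solutions of arbitrary sign were ruled out for $\lambda=0$ by Lazzo-Schmidt \cite{LS}. The principle that critical dimensions are those in which the fundamental solution is locally square integrable was put forward by Jannelli \cite{J}.

\smallskip\noindent The closest work is \cite{R}, which contains the only earlier proof of Theorem \ref{th:1} that we know. It extracts bubbles from a family of solutions as $\lambda\to 0$, identifies them through a classification theorem, and controls the solutions beyond the widest bubble by means of pointwise estimates for the Green's function of a polyharmonic operator with a Hardy-type potential. Carletti-Premoselli \cite{CP} have since developed a blow-up theory for solutions of bounded energy on general domains; for the operator in \eqref{eq:u}, their compactness theorem concerns $n>6k$.

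\medskip\noindent Our argument deals with one solution at a time and needs no compactness, classification, Green's function or elliptic estimate. Let $u\not\equiv 0$ be a radial solution, and let $\beta$ be the value of $|\partial_\nu^ku|$ on $\partial B$. By the Pohozaev-Pucci-Serrin identity, $\beta^2$ is a fixed multiple of $\lambda\int_Bu^2\,dx$. So, as in \cite{PS,G:positive}, the task is to bound $\int_Bu^2\,dx$ by a multiple of $\beta^2$. By counting zeros, we find a radius $\rho\in(0,1)$ such that
$$|u(x)|\leq \beta|x|^{2k-n}\hbox{ for }\rho\leq |x|\leq 1\quad\hbox{ and }\quad\rho^{n-2k}\leq C\beta^2,$$
the latter for $\lambda$ small. When $n<4k$, the first inequality takes care of $B\setminus B_\rho$. When the energy is bounded, the ball $B_\rho$ contributes $O(\rho^{2k})$, which the second inequality controls.

\smallskip\noindent Several ingredients are borrowed. The splitting of $\int_B u^2\,dx$ is the one made at the end of Robert's proof, with $\rho$ in place of the scale of the widest bubble. The Emden-Fowler change of variable and the resulting factorization of $(-\Delta)^k$ are classical. So is the use of Rolle's theorem along the factors of a disconjugate operator, see for instance Elias \cite{E}. K\"onig \cite{K} has recently counted sign changes for the same factorized operator on the whole line, in order to classify positive singular solutions. Pohozaev multipliers with a radial weight go back to \cite{BN}. What we add is the pair of estimates in Proposition \ref{prop:outer}, and the universal bound in Proposition \ref{prop:tail}.

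\smallskip\noindent Theorem \ref{th:1} is proved in Sections \ref{sec:prelim} to \ref{sec:poho}, and Theorem \ref{th:2} in Section \ref{sec:free}. The proofs use none of the results quoted above. The hypothesis $n<4k$ is needed only from Proposition \ref{prop:gap} on.

\smallskip\noindent{\it Notations:} The letter $C$ stands for positive constants that depend on $n$ and $k$ alone. We write $B_r$ for the ball of radius $r$ centered at $0$, $\omega_{n-1}$ for the area of $\partial B$, and $u(r)$ for the value of a radial function at $|x|=r$. Zeros are counted without multiplicity.

\section{Preliminary reductions}\label{sec:prelim}
In the rest of the paper, $\lambda>0$ and $u\in C^{2k}(\overline{B})$ is a radial solution of \eqref{eq:u} with $u\not\equiv 0$. We set
$$a:=\frac{n-2k}{2},\qquad a_j:=a+2j\ \hbox{ for }0\leq j<k,$$
and
$$P:=\prod_{j=0}^{k-1}(a_j+\partial_t)(a_j-\partial_t)=\sum_{j=0}^k(-1)^jc_j\partial_t^{2j}.$$
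All the $c_j$ are positive, with $c_k=1$ and $c_0=\prod_{j<k}a_j^2$. For $t\geq 0$, we define
$$v(t):=e^{-at}u(e^{-t}),\qquad q(t):=\lambda e^{-2kt}+|v(t)|^{\crit-2}>0,\qquad \beta:=|v^{(k)}(0)|.$$

\begin{lemma}\label{lem:ode} The function $v\in C^{2k}([0,+\infty))$ satisfies
\begin{equation}\label{eq:v}\left\{\begin{array}{ll}
Pv=qv&\hbox{ in }[0,+\infty)\\
v^{(j)}(0)=0&\hbox{ for }0\leq j<k\\
v^{(j)}(t)=O(e^{-at})&\hbox{ as }t\to+\infty,\hbox{ for }0\leq j\leq 2k
\end{array}\right\}
\end{equation}
\end{lemma}
\begin{proof} The last two lines come from the boundary conditions and from $u\in C^{2k}(\overline{B})$. Write $r=e^{-t}$. On radial functions, $r^2\Delta=r\partial_r(r\partial_r+n-2)$, and therefore
$$-\Delta\left(r^{-s}w(t)\right)=r^{-s-2}(s+\partial_t)(n-2-s-\partial_t)w$$
for $s\in\rr$ and $w$ of class $C^2$. We use this with $s=a_0,\dots,a_{k-1}$ in turn. Since $n-2-a_j=a_{k-1-j}$, we obtain $(-\Delta)^ku=r^{-a-2k}Pv$. Since $a(\crit-2)=2k$, we also have $\lambda u+|u|^{\crit-2}u=r^{-a-2k}qv$.
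\end{proof}

\begin{lemma}\label{lem:finite} The function $v$ has finitely many zeros.
\end{lemma}
\begin{proof} At a finite accumulation point of zeros, $v,\dots,v^{(2k-1)}$ would vanish by Rolle's theorem. Uniqueness for the linear equation $Pv=qv$ would then give $v\equiv 0$. So the zeros of $v$ have no finite accumulation point.

\smallskip\noindent Suppose that they are unbounded, so that the zeros of $u$ accumulate at $r=0$. As $\Delta=r^{1-n}\partial_r r^{n-1}\partial_r$, Rolle's theorem shows that the zeros of $\Delta^ju$ do so too. Hence $\Delta^ju(0)=0$ for $0\leq j<k$. A radial function $w\in C^2(\overline B)$ with $w(0)=0$ satisfies
$$w(r)=\int_0^rs^{1-n}\int_0^s\sigma^{n-1}\Delta w(\sigma)\,d\sigma\,ds,\quad\hbox{ so }\quad\sup_{B_r}|w|\leq r^2\sup_{B_r}|\Delta w|.$$
Applying this $k$ times and using \eqref{eq:u}, we find
$$\sup_{B_r}|u|\leq r^{2k}\left(\lambda+\Vert u\Vert_\infty^{\crit-2}\right)\sup_{B_r}|u|.$$
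Thus $u$ vanishes near $0$, and $v$ vanishes on an interval. This contradicts the first paragraph.
\end{proof}

\section{Analysis on the outermost nodal domain}\label{sec:outer}
The next proposition is the heart of the paper. It is a linear statement: its proof uses only \eqref{eq:v}, Lemma \ref{lem:finite} and the positivity of $q$.

\begin{proposition}\label{prop:outer} We have $\beta>0$, and there exists $T>0$ such that
\begin{equation}\label{eq:outer}
q(T)\geq c_0\quad\hbox{ and }\quad |v(t)|\leq \beta e^{at}\hbox{ for all }t\in[0,T].
\end{equation}
\end{proposition}
\begin{proof} We apply the $2k$ factors of $P$ to $v$ one at a time. Put $a_{k+j}:=a_j$ for $0\leq j<k$, and define $y_0:=v$ and
\begin{equation}\label{def:y}
y_{j+1}:=\left\{\begin{array}{ll}
a_jy_j+y_j'=e^{-a_jt}\left(e^{a_jt}y_j\right)'&\hbox{ if }0\leq j<k,\\[3pt]
a_jy_j-y_j'=-e^{a_jt}\left(e^{-a_jt}y_j\right)'&\hbox{ if }k\leq j<2k.
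\end{array}\right.
\end{equation}
By \eqref{eq:v}, every $y_j$ tends to $0$ at $+\infty$, and
$$y_0(0)=\dots=y_{k-1}(0)=0,\qquad |y_k(0)|=\beta,\qquad y_{2k}=qv.$$

\medskip\noindent{\bf Step 1: The zeros interlace.} Let $N_j\leq+\infty$ be the number of zeros of $y_j$ in $(0,+\infty)$, and let $t_1<\dots<t_m$ be some of these zeros.
\begin{itemize}
\item If $j<k$, then $e^{a_jt}y_j$ also vanishes at $0$. By Rolle's theorem, $y_{j+1}$ has a zero in each of the $m$ intervals $(0,t_1),\dots,(t_{m-1},t_m)$.
\item If $k\leq j<2k$, then $e^{-a_jt}y_j$ tends to $0$ at $+\infty$. So $y_{j+1}$ has a zero in each of the $m$ intervals $(t_1,t_2),\dots,(t_m,+\infty)$.
\end{itemize}
Hence $N_0\leq N_1\leq\dots\leq N_{2k}$. Now $N_{2k}=N_0$ because $q>0$, and $N_0$ is finite by Lemma \ref{lem:finite}. So all the $N_j$ are equal. Taking $m=N_0$, we see that $y_{j+1}$ has exactly one zero in each of the listed intervals, and no other positive zero.

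\smallskip\noindent Let $\tau_j$ be the first positive zero of $y_j$, with $\tau_j:=+\infty$ for all $j$ if $N_0=0$. Then $\tau_{2k}=\tau_0$, and we have:
\begin{itemize}
\item[(a)] if $j<k$, then $\tau_{j+1}\leq\tau_j$ and $e^{a_jt}|y_j|$ decreases on $(\tau_{j+1},\tau_j)$;
\item[(b)] if $k\leq j<2k$, then $\tau_j\leq \tau_{j+1}$ and $e^{-a_jt}|y_j|$ decreases on $(0,\tau_j)$.
\end{itemize}
Indeed, in each case neither $y_j$ nor $y_{j+1}$ vanishes on the interval in question (which is empty in (a) when $N_0=0$). By \eqref{def:y}, the function is then positive and monotone there, and it tends to $0$ at the right endpoint.

\medskip\noindent{\bf Step 2: Comparison of the maxima.} For $\gamma\geq 0$ and $0\leq j\leq 2k$, we set
$$m_j(\gamma):=\sup_{0<t<\tau_j}e^{-\gamma t}|y_j(t)|>0.$$
Since $y_j(t)\to 0$ as $t\to\tau_j$, this supremum is attained at some $s\in[0,\tau_j)$. We claim that
\begin{align}
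(a_j+\gamma)\,m_j(\gamma)&\leq m_{j+1}(\gamma)&&\hbox{ for }0\leq j<k,\label{ineq:up}\\
a_j\,m_j(0)&\leq m_{j+1}(0)&&\hbox{ for }k\leq j<2k.\label{ineq:down}
\end{align}
Let $j<k$. Then $s>0$ because $y_j(0)=0$. So $y_j'(s)=\gamma y_j(s)$, that is $y_{j+1}(s)=(a_j+\gamma)y_j(s)$. By (a), $e^{-\gamma t}|y_j|$ decreases on $(\tau_{j+1},\tau_j)$, so $s\leq\tau_{j+1}$. This gives \eqref{ineq:up}.

\smallskip\noindent Let $k\leq j<2k$ and $\gamma=0$. Then $y_j(s)y_j'(s)\leq 0$, with equality if $s>0$. So $|y_{j+1}(s)|\geq a_j|y_j(s)|$. By (b), $s<\tau_{j+1}$. This gives \eqref{ineq:down}.

\medskip\noindent{\bf Step 3: End of the proof.} Since $a_k=a$, property (b) shows that $m_k(a)=|y_k(0)|=\beta$. We chain the inequalities \eqref{ineq:up} with $\gamma=a$. As $a_j+a\geq n-2k\geq 1$, we obtain $0<m_0(a)\leq\beta$. Thus $\beta>0$ and
$$|v(t)|\leq\beta e^{at}\hbox{ for all }t\in[0,\tau_0).$$
Next, let $T\in(0,\tau_0)$ be a point where $m_{2k}(0)$ is attained. Chaining \eqref{ineq:up} and \eqref{ineq:down} with $\gamma=0$, and recalling that $c_0=a_0\cdots a_{2k-1}$, we obtain
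$$c_0\,m_0(0)\leq m_{2k}(0)=q(T)|v(T)|\leq q(T)\,m_0(0).$$
So $q(T)\geq c_0$, and \eqref{eq:outer} holds.
\end{proof}

\section{Conclusion via a Pohozaev identity on the half-line}\label{sec:poho}
For $\psi\equiv1$, the identity below is the radial case of the one of Pucci-Serrin \cite{PS:id}. This is the only case needed for Theorem \ref{th:1}. We allow a weight in view of Section \ref{sec:free}.

\begin{lemma}\label{lem:poho} Let $\psi\in C^\infty([0,+\infty))$ be bounded, together with each of its derivatives. Then
\begin{multline}\label{eq:poho:psi}
\frac{\psi(0)}{2}\beta^2+\int_0^\infty Q_\psi\,dt+\int_0^\infty\psi'\left(\frac{|v|^{\crit}}{\crit}-\frac{c_0}{2}v^2+\frac{\lambda}{2}e^{-2kt}v^2\right)dt\\
=k\lambda\int_0^\infty\psi e^{-2kt}v^2\,dt,
\end{multline}
where
\begin{equation}\label{def:Q}
Q_\psi:=\sum_{j=1}^kc_j\left(\Big(j-\frac12\Big)\psi'\,(v^{(j)})^2+\sum_{l=2}^j\binom{j}{l}\psi^{(l)}v^{(j)}v^{(j+1-l)}\right).
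\end{equation}
In particular, the choice $\psi\equiv 1$ gives
\begin{equation}\label{eq:poho}
\beta^2=2k\lambda\int_0^\infty e^{-2kt}v^2\,dt.
\end{equation}
\end{lemma}
\begin{proof} We multiply $Pv=qv$ by $g:=\psi v'$ and integrate. By \eqref{eq:v}, all the integrals converge and no boundary term arises at $+\infty$. At the origin, $g^{(l)}(0)=0$ for $l<k-1$ and $g^{(k-1)}(0)=\psi(0)v^{(k)}(0)$. Integrating the term of order $2j$ by parts $j$ times, we find
$$\int_0^\infty g\,Pv\,dt=\psi(0)\beta^2+\sum_{j=0}^kc_j\int_0^\infty v^{(j)}g^{(j)}\,dt.$$
We expand $g^{(j)}=\sum_{l=0}^j\binom{j}{l}\psi^{(l)}v^{(j+1-l)}$, and for $l=0$ we use
$$\int_0^\infty\psi v^{(j)}v^{(j+1)}\,dt=-\frac{\psi(0)}{2}v^{(j)}(0)^2-\frac12\int_0^\infty\psi'\,(v^{(j)})^2\,dt.$$
This leads to
$$\int_0^\infty g\,Pv\,dt=\frac{\psi(0)}{2}\beta^2+\int_0^\infty\left(Q_\psi-\frac{c_0}{2}\psi'v^2\right)dt.$$
On the other side, since $v(0)=0$, one integration by parts gives
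$$\int_0^\infty g\,qv\,dt=-\int_0^\infty\left(\psi'\frac{|v|^{\crit}}{\crit}+\frac{\lambda}{2}(\psi'-2k\psi)e^{-2kt}v^2\right)dt.$$
Equating the two expressions proves \eqref{eq:poho:psi}.
\end{proof}

\begin{proposition}\label{prop:gap} Suppose that $2k<n<4k$. Let $T$ be given by Proposition \ref{prop:outer}, and let $K>0$ be such that
\begin{equation}\label{eq:tail}
\int_T^\infty e^{-2kt}v^2\,dt\leq K(1+\beta^2)e^{-2kT}.
\end{equation}
Then, with $\kappa:=(c_0/2)^{\frac{1}{\crit-2}}$, we have
\begin{equation}\label{eq:gap}
\lambda\geq\min\left\{\frac{c_0}{2},\ \frac{1}{2k(1+K+K\kappa^{-2})}\right\}.
\end{equation}
\end{proposition}
\begin{proof} We may assume that $\lambda\leq c_0/2$. Then $q(T)\geq c_0$ forces $|v(T)|\geq\kappa$. Since $2(k-a)=4k-n\geq 1$, we deduce from \eqref{eq:outer} that
$$\kappa\leq\beta e^{aT}\leq\beta e^{kT}\quad\hbox{ and }\quad\int_0^Te^{-2kt}v^2\,dt\leq\beta^2\int_0^\infty e^{-(4k-n)t}\,dt\leq\beta^2.$$
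By the first of these inequalities, the right-hand side of \eqref{eq:tail} is at most $K(\kappa^{-2}+1)\beta^2$. So \eqref{eq:poho} gives
$$\beta^2\leq 2k\lambda\left(1+K+K\kappa^{-2}\right)\beta^2,$$
and we divide by $\beta^2>0$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{th:1}.} Let $u\not\equiv0$ be a radial solution with $\Vert u\Vert_{\crit}\leq M$. Since $a\cdot\crit=n$, we have $\omega_{n-1}\int_0^\infty|v|^{\crit}dt=\int_B|u|^{\crit}dx\leq M^{\crit}$. As $v^2\leq 1+|v|^{\crit}$, it follows that
$$\int_T^\infty e^{-2kt}v^2\,dt\leq\left(1+\frac{M^{\crit}}{\omega_{n-1}}\right)e^{-2kT}.$$
So \eqref{eq:tail} holds with $K:=1+M^{\crit}/\omega_{n-1}$. The theorem follows, with $\lambda_0(n,k,M)$ equal to the right-hand side of \eqref{eq:gap}.\qed

\section{Removing the bound on the energy}\label{sec:free}
It remains to obtain \eqref{eq:tail} with a constant $K$ that does not depend on the solution.

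\begin{proposition}\label{prop:tail} There exists $K=K(n,k)>0$ such that \eqref{eq:tail} holds for all $T\geq0$.
\end{proposition}
\begin{proof} We apply Lemma \ref{lem:poho} to the slowly increasing weight
$$\psi(t):=\arctan(\eps(t-T)),\qquad\psi'(t)=\frac{\eps}{1+\eps^2(t-T)^2},$$
where $\eps\in(0,1]$ is chosen in Step 1.

\medskip\noindent{\bf Step 1: $Q_\psi\geq 0$ for some $\eps=\eps(n,k)$.} Since $\arctan'(s)$ is the imaginary part of $(s-\mathrm{i})^{-1}$, we have
$$|\arctan^{(l)}(s)|\leq (l-1)!\,(1+s^2)^{-l/2}\leq(l-1)!\,\arctan'(s)\hbox{ for }l\geq 2\hbox{ and }s\in\rr.$$
Hence $|\psi^{(l)}|\leq C\eps\psi'$ for $2\leq l\leq k$. Only $v',\dots,v^{(k)}$ appear in \eqref{def:Q}, and not $v$ itself. Therefore
$$Q_\psi\geq\left(\frac12\min_{1\leq j\leq k}c_j-C\eps\right)\psi'\sum_{j=1}^k(v^{(j)})^2.$$
We fix $\eps=\eps(n,k)$ so small that the first factor is nonnegative.

\medskip\noindent{\bf Step 2: The integral bound.} In \eqref{eq:poho:psi}, we discard the nonnegative terms $Q_\psi$ and $\frac{\lambda}{2}\psi'e^{-2kt}v^2$. Using \eqref{eq:poho} twice, together with $\psi-\psi(0)\leq\pi$, we obtain
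$$\int_0^\infty\psi'\left(\frac{|v|^{\crit}}{\crit}-\frac{c_0}{2}v^2\right)dt\leq k\lambda\int_0^\infty(\psi-\psi(0))e^{-2kt}v^2\,dt\leq\frac{\pi}{2}\beta^2.$$
Since $\crit>2$, we have $s^2\leq\frac{|s|^{\crit}}{\crit}-\frac{c_0}{2}s^2+C$ for all $s\in\rr$. As $\int_0^\infty\psi'\,dt\leq\pi$, it follows that
$$\int_0^\infty\psi'v^2\,dt\leq C(1+\beta^2).$$
Finally, $\psi'(t)\geq\eps e^{-2k(t-T)}$ for $t\geq T$. So \eqref{eq:tail} holds with $K:=C/\eps$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{th:2}.} If \eqref{eq:u} has a radial solution $u\not\equiv0$ for some $\lambda>0$, then Propositions \ref{prop:gap} and \ref{prop:tail} give \eqref{eq:gap} with $K=K(n,k)$. The right-hand side of \eqref{eq:gap} is then a positive number that depends only on $n$ and $k$, and we take it as $\lambda_0(n,k)$.\qed

\end{document}
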